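# Moment matching, a Chebyshev problem for entire functions, and the sifting limit in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the general sieve of dimension $\kappa$ as $\kappa\to\infty$. We show that its sifting limit is $\beta_\kappa=2\kappa-(c_*+o(1))\kappa^{1/3}$, where $c_*\in(0.12,0.71)$ is determined by an extremal problem of Chebyshev type. This improves both of the previous bounds $(2/e+o(1))\kappa\le\beta_\kappa\le2\kappa+O(1)$. In particular, Selberg's value $2\kappa$ is correct to first order but is not exact. We also determine the limits of the optimal upper and lower sieve functions throughout the critical window, which has width $\kappa^{1/3}$. The method is the duality between moment matching and extremal polynomials, which Wu and Yang used to estimate the number of unseen symbols.

## 1 Introduction

### 1.1 Model

A sieve estimates how many members of a sequence have no prime factor below $z$, given only how many are divisible by each small modulus. Write $P(z)=\prod_{p<z}p$. Suppose that a nonnegative sequence $(c_n)$ satisfies $\sum_{d\mid n}c_n=g(d)X+r_d$ for $d\mid P(z)$, where $g$ is multiplicative and $0\le g(p)<1$. Put
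$$V(z)=\prod_{p<z}(1-g(p)),\qquad h(q)=\prod_{p\mid q}\frac{g(p)}{1-g(p)}.$$
Following [Iwa80], we say that $g$ has *dimension* $\kappa$ if, for some $K$,
$$\frac{V(w)}{V(z)}\le\Big(\frac{\log z}{\log w}\Big)^{\kappa}\Big(1+\frac K{\log w}\Big),\qquad 2\le w<z.\tag{1}$$

A real function $\theta$ on the divisors of $P(z)$ has *level* $s$ if $\theta(q)=\sum_{d\mid q}\lambda_d$ with $\lambda_d=0$ for $d>z^s$. It is a *lower sieve* if $\theta\le\mathbf 1_{\{q=1\}}$, and an *upper sieve* if $\theta\ge\mathbf 1_{\{q=1\}}$. A sieve bounds $\sum_{(n,P(z))=1}c_n$ on the corresponding side by $XV(z)\mathfrak m(\theta)+\sum_d\lambda_dr_d$, where
$$\mathfrak m(\theta)\triangleq\frac1{V(z)}\sum_d\lambda_dg(d)=\sum_{q\mid P(z)}\theta(q)h(q).\tag{2}$$

Let $f_\kappa(s)$ be the supremum of those $c$ with the following property: for every $g$ of dimension $\kappa$ and all large $z$, some lower sieve of level $s$, with weights $\lambda_d$ bounded independently of $z$, has $\mathfrak m(\theta)\ge c$. Define $F_\kappa(s)$ as the analogous infimum for upper sieves. The *sifting limit* is
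$$\beta_\kappa\triangleq\inf\{s: f_\kappa(s)>0\}.$$
It is the least level at which sieve information alone guarantees a survivor.

### 1.2 Main results

For real $x$ put $\Psi_x(\tau)=\frac23\tau^3-x\tau$. Let $\mathcal H_x$ be the set of entire functions $H$, real on $\mathbb R$, such that
$$|H(\tau^2)|\le\exp(\operatorname{Im}\Psi_x(\tau))\qquad\text{whenever }\operatorname{Im}\tau\ge0.\tag{3}$$
For real $\tau$, this says that $|H|\le1$ on $[0,\infty)$. Elsewhere it plays the role of a bound on the degree. Define
$$\Gamma(x)\triangleq\sup_{H\in\mathcal H_x}H(0).$$

**Lemma 1.** *The supremum is attained, and $\Gamma:\mathbb R\to[0,1]$ is continuous and nonincreasing. There is $x_*\in[-1.0188,-0.1738]$ such that $\Gamma(x)=1$ if and only if $x\le x_*$. For $x\ge0$ we have $\Gamma(x)\le\exp(-x^{3/2}/2)$.*

The first theorem identifies both optimal sieve functions.

**Theorem 1.** *Fix $x\in\mathbb R$ and let $s=2\kappa+x(\kappa/3)^{1/3}$. As $\kappa\to\infty$,*
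$$F_\kappa(s)\to1+\Gamma(x),\qquad f_\kappa(s)\to1-\Gamma(x).$$
*If $x<x_*$, then $f_\kappa(s)=0$ for all large $\kappa$.*

There are thus three regimes.

- **Parity regime**, $x<x_*$. No lower bound is possible, and upper bounds lose a factor of two, as in the linear sieve.
- **Critical regime**, $x>x_*$ fixed. The sifted sum is determined up to a factor $1\pm\Gamma(x)$, and no better.
- **Asymptotic regime**, $x\to\infty$. The sifted sum is determined up to a factor $1+o(1)$.

The second theorem concerns the sifting limit.

**Theorem 2.** *For every $\kappa>0$,*
$$\beta_\kappa\ge2\kappa-(3\pi^2\kappa/4)^{1/3}.\tag{4}$$
*Furthermore, as $\kappa\to\infty$,*
$$\beta_\kappa=2\kappa-(c_*+o(1))\kappa^{1/3},\qquad c_*=-3^{-1/3}x_*\in(0.12,\,0.71).\tag{5}$$

The impossibility statements are proved for the single density $g(p)=\kappa/(p+\kappa)$ and for weights of any size. The sieves work for every $g$ satisfying (1) and have bounded weights. The theorems are therefore unaffected by the usual variations in the definitions.

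We do not have a closed form for $c_*$ or a rate for the $o(1)$ terms. The optimal sieves are obtained by duality and are not given by a formula.

### 1.3 Previous work

The classical values are $\beta_{1/2}=1$ and $\beta_1=2$; see [Iwa80, Sel91, FI10]. For large $\kappa$, the Rosser–Iwaniec sieve gives $\beta_\kappa\le(3.591\ldots+o(1))\kappa$. The sieve of Ankeny and Onishi [AO64] gives $(2.445\ldots+o(1))\kappa$. Selberg's $\Lambda^2\Lambda^-$ sieve [Sel91] gives $2\kappa+\frac{19}{36}+o(1)$, and was developed further by Blight [Bli10] and Franze [Fra11]. These results suggest that $\beta_\kappa$ equals $2\kappa$, or is at least asymptotic to it, a guess usually attributed to Selberg.

Much less was known in the other direction. Selberg considered a model problem in which all sifting primes have the same size. It asks for a polynomial of degree $R$ that is nonpositive at the positive integers and has positive mean under the Poisson law with mean $v$. From it he deduced $\beta_\kappa\ge(1/e+o(1))\kappa$.

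The closest work to ours is Brady's thesis [Bra17]. Brady placed the critical degree of the model problem between $2v-O(\sqrt v)$ and $2v-\Omega(v^{1/3})$. He deduced $\beta_\kappa\ge(2/e+o(1))\kappa$, the best lower bound we know of. The exponent $1/3$ appears in his analysis of the model, as does the observation that integrality allows one to beat a square. Our arguments treat primes of all sizes at once.

Our plan comes from Wu and Yang [WY15]. They ask how far the mass at zero can differ between two laws whose low moments agree, and answer by Poissonization and by duality with a Chebyshev problem. Here the mass at zero is the chance of being divisible by no sifting prime, the moments are the numbers $g(d)$, and the Chebyshev problem is (3).

Several ingredients are classical:

- The view of the sieve as a linear program, and the test functions of Section 3, are Selberg's [Sel91].
- The isometry in Lemma 5 is his diagonalization, in the Poisson form of [LP11].
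- The phase inequality behind (4) is that of the Erdős–Lax theorem [Lax44].
- The passage from a unimodular symbol to the Airy function resembles the one in [BDJ99].

### 1.4 Organization

Section 2 describes the obstruction to sifting, and Section 3 describes how the optimal sieves are found. The proofs are in Sections 4 and 5. Lemma 1 is proved in Appendix A.

### 1.5 Notations

Throughout, $a\triangleq(\kappa/3)^{1/3}$ and $t_p\triangleq\log p/\log z$. The limit $z\to\infty$ is always taken before $\kappa\to\infty$. We write $\hat b(\tau)=\int b(y)e^{i\tau y}dy$ and $\operatorname{Si}(\omega)=\int_0^\omega\frac{\sin t}t\,dt$.

We use these facts about the Airy function [DLMF, Chapter 9].

- Its Fourier transform is $e^{-i\tau^3/3}$.
- $|\mathrm{Ai}(\zeta)|\le C|\exp(-\frac23\zeta^{3/2})|$ for $|\arg\zeta|\le\pi$.
- $\mathrm{Ai}(y)=-2\operatorname{Re}(\jmath\,\mathrm{Ai}(\jmath y))$ for real $y$, where $\jmath=e^{2\pi i/3}$.
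- The maximum of $|\mathrm{Ai}|$ on $\mathbb R$ is attained at $-1.01879\ldots$.

For fixed $y$ and large $\tau$ with $\operatorname{Im}\tau\ge0$, the branch of $(y-\tau^2)^{1/2}$ asymptotic to $-i\tau$ satisfies
$$\tfrac23(y-\tau^2)^{3/2}=i\Psi_y(\tau)+O(1/|\tau|).\tag{6}$$

## 2 Lower bound on the level

In this section and in Section 4, $g(p)=\kappa/(p+\kappa)$. This density has dimension $\kappa$ by Mertens' theorem. Put
$$\|\theta\|\triangleq\sum_{q>1}|\theta(q)|h(q).$$
By (2), a lower sieve has $\mathfrak m(\theta)=\theta(1)-\|\theta\|$ and an upper sieve has $\mathfrak m(\theta)=\theta(1)+\|\theta\|$. Suppose that, for some $\gamma\in[0,1]$ and all large $z$,
$$\|\theta\|\ge\gamma|\theta(1)|\qquad\text{for every }\theta\text{ of level }s.\tag{7}$$
Then $f_\kappa(s)\le1-\gamma$ and $F_\kappa(s)\ge1+\gamma$.

Inequality (7) is a statement about moment matching. By duality, it holds exactly when some $\chi$ with $|\chi|\le1$ and $\chi(1)=\gamma$ satisfies $\sum_q\chi(q)\theta(q)h(q)=0$ for all $\theta$ of level $s$. The two laws $V(z)h(q)(1\pm\chi(q))$ then both give probability $g(d)$ to the event $d\mid q$, for every $d\le z^s$. Their masses at $q=1$ are $(1\pm\gamma)V(z)$. Our $\chi$ is essentially $\mu(q)H(\log q/(a\log z))$ with $H\in\mathcal H_x$.

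To prove (7), we reduce to one complex variable. Let
$$Z(\omega)=\prod_{p<z}\big(1+g(p)e^{i\omega t_p}\big),\qquad Q(\omega)=\sum_d\lambda_d\mu(d)g(d)d^{i\omega/\log z}.$$
If $\theta$ has level $s$, the frequencies of $Q$ lie in $[0,s]$.

**Lemma 2.** *There is a real signed measure $\rho$ on $(0,\infty)$, of total variation at most $\|\theta\|$, such that for $\operatorname{Im}\omega\ge0$,*
$$M(\omega)\triangleq\frac{Q(\omega)}{Z(\omega)}=\theta(1)+\int e^{i\omega v}d\rho(v).$$
*For fixed real $\omega$, we have $\arg Z(\omega)\to\kappa\operatorname{Si}(\omega)$ as $z\to\infty$.*

If (7) fails with $\gamma=1$, then $Q$ must follow the phase of $Z$, which turns at speed about $\kappa$. But $Q$ then has no zeros in the upper half-plane, so its phase turns at speed at most $s/2$. This gives the first proposition.

**Proposition 1.** *If $0\le s<2\kappa-(3\pi^2\kappa/4)^{1/3}$, then (7) holds with $\gamma=1$.*

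The cubic term of $\operatorname{Si}$ gives the sharp form.

**Proposition 2.** *Let $x<x_1$ and $s=2\kappa+xa$. For every $\gamma<\Gamma(x_1)$, (7) holds for all large $\kappa$. If $\Gamma(x_1)=1$, it holds with $\gamma=1$ for all large $\kappa$.*

## 3 Optimal sieves via Poissonization and duality

Let $\delta=\kappa^{-2}$, and let $m$ be the measure $\kappa\,dt/t$ on $[\delta,1]$. A *configuration* is a finite list $A=(t_1,\dots,t_n)$ of points of $[\delta,1]$. Write $N(A)=n$ and $U(A)=\sum_it_i$.

Let $\mathcal C_s$ consist of the functions $\theta(A)=\sum_{B\subseteq A}\lambda(B)$, where $\lambda$ is symmetric, continuous on each $[\delta,1]^k$, and zero when $U(B)>s$. Then $N,U\in\mathcal C_1$ and $\mathcal C_s\cdot\mathcal C_{s'}\subseteq\mathcal C_{s+s'}$. The analogue of (2) is
$$I(\theta)\triangleq\sum_{n\ge0}\frac1{n!}\int\theta(t_1,\dots,t_n)\,dm^{\otimes n}.$$

**Lemma 3.** *There are numbers $\epsilon_\kappa\to0$ with the following property, for every $s$ and $\theta\in\mathcal C_s$. If $\theta\le\mathbf 1_\emptyset$, then $f_\kappa(s+2)\ge I(\theta)-\epsilon_\kappa$. If $\theta\ge\mathbf 1_\emptyset$, then $F_\kappa(s+2)\le(1+\epsilon_\kappa)I(\theta)$.*

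Consider the space of functions whose absolute value is dominated by a member of $\mathcal C_s$. A *matching functional* is a positive linear functional $L$ on this space that agrees with $I$ on $\mathcal C_s$. It stands for an arbitrary sequence with the prescribed moments. The main step is to show that every such functional resembles the examples of Section 2.

**Proposition 3.** *Fix $x$ and let $s=2\kappa+xa-2$. For any choice of matching functionals $L=L_\kappa$,*
$$\limsup_{\kappa\to\infty}|L(\mathbf 1_\emptyset)-1|\le\Gamma(x).$$

We test $L$ on products of Selberg weights. A *profile* is a smooth real function $b$ whose support lies in $(-\infty,x/2)$ and whose derivative has compact support. It is a *bump* if $b(-\infty)=0$. For a general profile we set $\hat b(\tau)=\widehat{b'}(\tau)/(-i\tau)$ for $\tau\ne0$.

Let $S$ be the sum of the points of a Poisson process with intensity $m$, and let $\Delta_tY(v)=Y(v)-Y(v+t)$. Define
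$$G_b(A)\triangleq\mathbb E\,[\Delta_{t_1}\cdots\Delta_{t_n}Y(S)],\qquad Y(v)=b\Big(\frac{v-\kappa}a\Big).\tag{8}$$
The coefficient of $B$ in $G_b$ is $(-1)^{|B|}\mathbb EY(S+U(B))$. Hence $G_b\in\mathcal C_{\kappa+ay_0}$, where $y_0<x/2$ is the top of the support of $b$. For fixed profiles and large $\kappa$, it follows that $G_{b_1}G_{b_2}$ times any quadratic polynomial in $N$ and $U$ belongs to $\mathcal C_s$.

These products detect the masses that $L$ gives to even and to odd configurations with $N\asymp a$. In the limit, the sum of the two masses is Lebesgue measure and their difference has a density $H$. Positivity forces $|H|\le1$, moment matching forces $H\in\mathcal H_x$, and $L(\mathbf 1_\emptyset)$ converges to $1+H(0)$.

## 4 Proof of lower bounds

### 4.1 Proof of Propositions 1 and 2

*Proof of Proposition 1.* Suppose that $\theta(1)>\|\theta\|$. For $\operatorname{Im}\omega\ge0$, Lemma 2 gives $\operatorname{Re}M\ge\theta(1)-\|\theta\|>0$, and clearly $|Z|\ge V(z)$. So $Q$ is bounded away from zero there, and
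$$B(\omega)=e^{is\omega}Q(-\omega)/Q(\omega)$$
is bounded and analytic in the closed upper half-plane.

Since $Q$ has real coefficients, $|B|=1$ on $\mathbb R$. The Phragmén–Lindelöf principle gives $|B|\le1$ in the half-plane. By the Cauchy–Riemann equations, $\arg B=s\omega-2\arg Q(\omega)$ is nondecreasing on $\mathbb R$. It vanishes at $0$, so for $T>0$,
$$sT\ge2\arg Z(T)+2\arg M(T)>2\arg Z(T)-\pi.$$
If this occurs for arbitrarily large $z$, then
$$s\ge\frac{2\kappa\operatorname{Si}(T)-\pi}T\ge2\kappa-\frac{\kappa T^2}9-\frac\pi T.$$
The choice $T=(9\pi/(2\kappa))^{1/3}$ contradicts the hypothesis on $s$. ∎

The second proof uses a Paley–Wiener theorem for convolution with $\mathrm{Ai}$.

**Lemma 4.** *Let $H$ be entire and real on $\mathbb R$. Suppose that, for every $j$,*
$$|H(\tau^2)|\le C_j(1+|\tau|)^{-j}\exp(\operatorname{Im}\Psi_x(\tau)),\qquad\operatorname{Im}\tau\ge0.$$
*Then $H$ and $k=H*\mathrm{Ai}$ are Schwartz functions on $\mathbb R$, and $k$ vanishes on $(-\infty,x)$.*

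*Proof of Proposition 2.* Take $H\in\mathcal H_{x_1}$ with $H(0)=\Gamma(x_1)$, and put $\eta=(x_1-x)/3$. Let $\phi$ be the Fourier transform of a smooth even probability density on $[-1,1]$. The entire function $H_1(u)=H(u)\phi(\eta\sqrt u)$ satisfies
$$H_1(0)=\Gamma(x_1),\qquad\sup_{u\ge0}|H_1(u)|\le1,\qquad\sup_{u\ge\eta}|H_1(u)|<1.\tag{9}$$
It also satisfies the hypothesis of Lemma 4 with parameter $x_1-\eta$. So $k=H_1*\mathrm{Ai}$ vanishes below $x_1-\eta$, and
$$H_1(u)=\frac1{2\pi}\int e^{-i\tau^3/3}\,\hat k(-\tau)e^{i\tau u}d\tau.$$

Define
$$H_{\kappa,z}(u)=\frac1{2\pi}\int\frac{Z(\tau/a)}{Z(-\tau/a)}\,e^{-2i\kappa\tau/a}\,\hat k(-\tau)e^{i\tau u}d\tau.$$
The factor in front of $\hat k$ is unimodular. As $z\to\infty$, it tends to $\exp(2i\kappa(\operatorname{Si}(\tau/a)-\tau/a))$, which in turn tends to $e^{-i\tau^3/3}$ as $\kappa\to\infty$. By dominated convergence, $H_{\kappa,z}\to H_1$ uniformly on $\mathbb R$.

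Now let $\theta$ have level $s$. Expanding $1/Z(-\omega)$ in geometric series gives
$$M(\omega)\frac{Z(\omega)}{Z(-\omega)}=\frac{Q(\omega)}{Z(-\omega)}=\sum_jc_je^{i\omega v_j},\qquad\sum_j|c_j|<\infty,\quad v_j\le s.$$
Hence, for $u_0\in[0,\eta]$,
$$\theta(1)H_{\kappa,z}(u_0)+\int H_{\kappa,z}\Big(u_0+\frac va\Big)d\rho(v)=\sum_jc_j\,k\Big(u_0+\frac{v_j-2\kappa}a\Big)=0,$$
because every argument of $k$ is at most $\eta+x<x_1-\eta$. Therefore
$$|\theta(1)|\,|H_{\kappa,z}(u_0)|\le\|\theta\|\sup_{u\ge0}|H_{\kappa,z}(u)|.$$

Taking $u_0=0$ proves the first assertion. If $\Gamma(x_1)=1$, then (9) and uniform convergence show that the supremum is eventually attained at a point of $[0,\eta]$. Taking that point as $u_0$ proves the second assertion. ∎

### 4.2 Lower bound parts of Theorems 1 and 2

Proposition 1 gives (4). Let $s=2\kappa+xa$. Applying Proposition 2 with $x_1\downarrow x$ and using the continuity of $\Gamma$, we obtain
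$$\limsup_{\kappa\to\infty} f_\kappa(s)\le1-\Gamma(x),\qquad\liminf_{\kappa\to\infty} F_\kappa(s)\ge1+\Gamma(x).$$
If $x<x_*$, take $x_1=x_*$. Then $f_\kappa(s)=0$ for large $\kappa$, and so $\beta_\kappa\ge2\kappa+(x_*-o(1))a$. ∎

### 4.3 Proof of lemmas

*Proof of Lemma 2.* For complex numbers $y_p\ne1$ and $d\mid P(z)$,
$$\prod_{p\mid d}y_p=\sum_{q:\ d\mid q\mid P(z)}\ \prod_{p\mid q}y_p\prod_{p<z,\ p\nmid q}(1-y_p).$$
Multiplying by $\lambda_d$ and summing gives
$$\sum_d\lambda_d\prod_{p\mid d}y_p=\prod_{p<z}(1-y_p)\sum_q\theta(q)\prod_{p\mid q}\frac{y_p}{1-y_p}.$$
The choice $y_p=g(p)$ is (2). Now take $y_p=-g(p)e^{i\omega t_p}$. The geometric series for $y_p/(1-y_p)$ has positive frequencies and real coefficients, whose absolute values sum to $h(p)$. This produces $\rho$.

Finally,
$$\arg Z(\omega)=\sum_{p<z}g(p)\sin(\omega t_p)+O_{\kappa,\omega}\Big(\sum_{p<z}g(p)^2t_p\Big).$$
The error is $O(1/\log z)$. By Mertens' theorem, the main term tends to $\kappa\int_0^1\sin(\omega t)\,dt/t$. ∎

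*Proof of Lemma 4.* On the discs $|u'-u|\le(1+|u|)^{-1/2}$ with real centers $u$, the exponent $\operatorname{Im}\Psi_x(\sqrt{u'})$ is uniformly bounded above. Cauchy's estimates then show that $H$ is Schwartz. So is $k$, since $\hat k=e^{-i\tau^3/3}\hat H$.

Fix $y<x$. Let $u=\tau^2$ lie in the closed upper half-plane, with $\tau$ in the first quadrant. Then $\arg(-\jmath u)\in[-\pi/3,2\pi/3]$, and for large $u$ we have $(\jmath(y-u))^{3/2}=-(y-u)^{3/2}$. By (6),
$$|\mathrm{Ai}(\jmath(y-u))|\le C\exp(-\operatorname{Im}\Psi_y(\tau)).$$
Since $\operatorname{Im}(\Psi_x-\Psi_y)\le0$, the product $H(u)\mathrm{Ai}(\jmath(y-u))$ decays faster than any power of $|u|$ in this half-plane. Its integral over $\mathbb R$ is therefore zero. Multiplying by $-2\jmath$ and taking real parts gives $k(y)=0$. ∎

## 5 Proof of upper bounds

### 5.1 Proof of Proposition 3

For a configuration of $n$ points, put
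$$\tau_n=\sqrt{\frac{2n}{3a}},\qquad u=\frac Ua\le\frac32\tau_n^2,$$
and let $D=(3\pi a)^{-1/2}$. We need the mean values of the functions (8) and their pointwise behavior. Both lemmas are proved in Section 5.3.

**Lemma 5.** *Fix a bump $b_1$ and a profile $b$. As $\kappa\to\infty$:*

1. *$G_{b_1}(\emptyset)=D(\int b_1+o(1))$ and $G_b(\emptyset)=\frac12b(-\infty)+o(1)$;*
2. *$I(G_{b_1}G_b)=D(\int b_1b+o(1))$ and $I(G_b^2)=O(1)$;*
3. *$I(\tau_N^2G_b^2)=D(\int b'^2+o(1))$;*
4. *$I((u-\tau_N^2)^2G_{b_1}^2)=o(D)$.*

Let
$$J_n=\int_0^\infty\tau^ne^{-3a\tau^2/4}d\tau,\qquad w(A)=\frac{J_n}{\pi a^n}\prod_it_i,$$
and let $T_n$ be a random variable with density $\tau^ne^{-3a\tau^2/4}/J_n$ on $(0,\infty)$.

**Lemma 6.** *Fix a profile $b$ and $R>0$. Uniformly over configurations with $0<\tau_n\le R$,*
$$\frac{G_b(A)}{w(A)}=\mathbb E\operatorname{Re}\Big[i^n\hat b(T_n)e^{i(T_n^3/6-uT_n/2)}\Big]+O(1/a).\tag{10}$$

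The variable $T_n^2$ has a gamma law with shape $(n+1)/2$, and $J_{n+1}=\tau_n^2J_{n-1}$. Thus, for $n\ge1$ and fixed $j\ge1$,
$$\mathbb ET_n^j=O(\tau_n^j),\qquad\frac1{\sqrt2\,\tau_n}\le\mathbb ET_n^{-1}\le\frac{\sqrt2}{\tau_n}.\tag{11}$$
On a fixed range $\epsilon\le\tau_n\le R$, the variable $T_n$ concentrates at $\tau_n$ and $\mathbb ET_n^{-2}$ is bounded. Uniformly on that range, (10) therefore becomes
$$G_b/w=\operatorname{Re}\big[i^n\hat b(\tau_n)e^{i(\tau_n^3/6-u\tau_n/2)}\big]+o(1).\tag{12}$$

For a profile with $b(-\infty)=1$, positivity gives $G_b(\emptyset)^2L(\mathbf 1_\emptyset)\le I(G_b^2)$. So $L(\mathbf 1_\emptyset)$ is bounded. Pass to a subsequence along which $L(\mathbf 1_\emptyset)\to c$. It suffices to find $H\in\mathcal H_x$ with $H(0)=c-1$, since $\mathcal H_x$ is closed under negation.

**Step 1: small and large configurations.** We claim that, for small $\epsilon>0$,
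$$\limsup_{\kappa\to\infty}D^{-1}L\big(w^2\mathbf 1_{\{0<\tau_N\le\epsilon\}}\big)=O(\epsilon).\tag{13}$$

Fix a profile $b$ with $b(-\infty)=1$ and support in $(-\infty,0)$. For $0<\alpha\le1$, the function $b_\alpha(y)=b(\alpha y)$ is again a profile, and $e_\alpha=-b_\alpha'$ is a bump. They satisfy
$$\hat e_\alpha(\tau)=1+O(\tau/\alpha),\qquad\hat b_\alpha(\tau)=\frac{\hat e_\alpha(\tau)}{i\tau},\qquad\int e_\alpha^2=O(\alpha).$$
For $0<\tau_n\le\epsilon$, (10) and (11) give
$$\frac{|G_{e_\alpha}|}w\ge1-\frac{C\epsilon}\alpha-o(1)\quad(n\text{ even}),\qquad\frac{\tau_n|G_{b_\alpha}|}w\ge\frac1{\sqrt2}-\frac{C\epsilon}\alpha-o(1)\quad(n\text{ odd}).$$
Take $\alpha$ to be a large constant multiple of $\epsilon$. Then $w^2\le4(G_{e_\alpha}^2+\tau_N^2G_{b_\alpha}^2)$ on this range, and Lemma 5 gives (13).

Next fix a bump $b_1$ and a profile $b_2$, and write $G_j=G_{b_j}$. For $0<\tau_n\le1$, we have $|G_1G_2|\le Cw^2$. To see this, use (10) and (11) together with the fact that $\hat b_1(0)$ and $\widehat{b_2'}(0)$ are real.

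- For even $n$, both $G_1/w$ and $G_2/w$ are $O(1)$.
- For odd $n$, we have $G_1/w=O(\tau_n)$ and $G_2/w=O(1/\tau_n)$.

For $\tau_n\ge R$, use instead $|G_1G_2|\le R^{-2}\tau_n^2(G_1^2+G_2^2)$ and Lemma 5(3). Altogether,
$$\limsup_{\kappa\to\infty}D^{-1}L\big(|G_1G_2|\,\mathbf 1_{\{0<\tau_N\le\epsilon\}\cup\{\tau_N\ge R\}}\big)=O(\epsilon+R^{-2}).\tag{14}$$

**Step 2: limit measures.** For $j\in\{0,1\}$, the map
$$\varphi\mapsto D^{-1}L\big(w^2\varphi(\tau_N,u)\mathbf 1_{\{N\equiv j\bmod2\}}\big)$$
is a positive functional on $C_c((0,\infty)\times[0,\infty))$, and hence a Radon measure.

Given $\epsilon$ and $R$, choose a bump $b$ with $\hat b\ne0$ on $[\epsilon,R]$. Since $\widehat{b'}=-i\tau\hat b$, (12) gives
$$w^2\le C(G_b^2+G_{b'}^2)\qquad\text{for }\epsilon\le\tau_N\le R.$$
By Lemma 5(2), the measures are locally bounded, so they converge vaguely along a further subsequence. By Lemma 5(4), their limits are supported on the curve $u=\tau^2$. We regard the limits as measures $\sigma_0,\sigma_1$ in the variable $\tau\in(0,\infty)$. On this curve, the phase in (12) equals $-\tau^3/3$.

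Put $\zeta_j(\tau)=\hat b_j(\tau)e^{-i\tau^3/3}$. Divide the identity $L(G_1G_2)=I(G_1G_2)$ by $D$, and split the left side with continuous cutoffs in $\tau_N$. Apply Lemma 5(1) to the empty configuration, (12) to the middle range, and (14) to the rest. Letting $\kappa\to\infty$, and then $\epsilon\to0$ and $R\to\infty$, we obtain
$$\frac c2\,\hat b_1(0)b_2(-\infty)+\int\operatorname{Re}\zeta_1\operatorname{Re}\zeta_2\,d\sigma_0+\int\operatorname{Im}\zeta_1\operatorname{Im}\zeta_2\,d\sigma_1=\int b_1b_2.\tag{15}$$
The integrals converge absolutely, by (12) and (14).

**Step 3: the sum of the two measures.** In (15), take $b_1=b_2=b(\cdot+r)$ for a bump $b$, and average over $r\in[0,r_0]$. The translation multiplies $\zeta_j$ by $e^{-i\tau r}$. So, as $r_0\to\infty$, both averaged integrands tend to $|\hat b|^2/2$ at every $\tau>0$. Fatou's lemma shows that $|\hat b|^2$ is integrable, and dominated convergence then gives
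$$\frac12\int|\hat b|^2d(\sigma_0+\sigma_1)=\int b^2=\frac1\pi\int_0^\infty|\hat b|^2d\tau.$$

By translation, this holds for all real $b\in C_c^\infty(\mathbb R)$. Applied to $b+b(\cdot+r)$, it shows that the finite measures $|\hat b|^2(\sigma_0+\sigma_1)$ and $\frac2\pi|\hat b|^2d\tau$ have the same cosine transform. Hence $\sigma_0+\sigma_1=\frac2\pi d\tau$. Since both measures are positive,
$$\sigma_0-\sigma_1=\frac2\pi H(\tau^2)\,d\tau$$
for a real measurable function $H$ on $(0,\infty)$ with $|H|\le1$.

**Step 4: the difference of the two measures.** Plancherel's formula for a bump and a profile reads
$$\int b_1b_2=\frac12\hat b_1(0)b_2(-\infty)+\frac1\pi\int_0^\infty\operatorname{Re}\big(\hat b_1\overline{\hat b_2}\big)d\tau.$$
The two integrands in (15) equal $\frac12\operatorname{Re}(\zeta_1\overline{\zeta_2})\pm\frac12\operatorname{Re}(\zeta_1\zeta_2)$. Subtract Plancherel's formula from (15), and put $W(\tau)=H(\tau^2)e^{-i\Psi_x(\tau)}$ for $\tau\in\mathbb R$. This gives
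$$\frac{c-1}2\,\hat b_1(0)b_2(-\infty)+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}W(\tau)e^{-ix\tau}\hat b_1(\tau)\hat b_2(\tau)\,d\tau=0.\tag{16}$$

First let $b_2$ be a bump, and let it approximate a point mass close to $x/2$. Then (16) gives $\int W\hat\varphi=0$ for every $\varphi\in C_c^\infty(-\infty,0)$. So $W$ is the boundary value of an analytic function in the lower half-plane, bounded by $1$. By conjugation, the same holds for $H(\tau^2)e^{i\Psi_x(\tau)}$ in the upper half-plane.

Thus $H(\tau^2)$ has locally bounded analytic extensions to both half-planes, with the same boundary values. By Morera's theorem it is entire. It is also even, so $H$ extends to an entire function, and $H\in\mathcal H_x$.

Finally, take $b_2(-\infty)=1$ and $\hat b_1(0)\ne0$. The integrand in (16) is analytic and decays rapidly in the closed lower half-plane, apart from a simple pole at $0$ with residue $H(0)\hat b_1(0)/i$. Its principal value is therefore $-\pi H(0)\hat b_1(0)$. Hence $c-1=H(0)$, as required. ∎

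### 5.2 Upper bound parts of Theorems 1 and 2

Let $s=2\kappa+xa-2$. On the functions dominated by $\mathcal C_s$, the functional
$$p(\varphi)=\inf\{I(\theta):\theta\in\mathcal C_s,\ \theta\ge\varphi\}$$
is finite and sublinear. By the Hahn–Banach theorem, each of the numbers
$$p(\mathbf 1_\emptyset)=\inf_{\theta\ge\mathbf 1_\emptyset}I(\theta),\qquad-p(-\mathbf 1_\emptyset)=\sup_{\theta\le\mathbf 1_\emptyset}I(\theta)$$
equals $L(\mathbf 1_\emptyset)$ for some linear $L\le p$. Any such $L$ is positive and agrees with $I$ on $\mathcal C_s$.

Proposition 3 and Lemma 3 now give
$$F_\kappa(2\kappa+xa)\le1+\Gamma(x)+o(1),\qquad f_\kappa(2\kappa+xa)\ge1-\Gamma(x)-o(1).$$
With Section 4.2, this proves Theorem 1. For $x>x_*$, the last bound is eventually positive. Hence $\beta_\kappa\le2\kappa+(x_*+o(1))a$, which completes the proof of (5). ∎

### 5.3 Proof of lemmas

*Proof of Lemma 3.* Consider first the primes in $[z^\delta,z)$. For a product $q$ of such primes, define $\theta_1(q)=\theta((t_p)_{p\mid q})$. This function has level $s$. Its weights are bounded, because $\lambda$ is continuous and vanishes on lists longer than $s/\delta$.

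By (1), $g(p)\to0$, and every weak limit point $m'$ of the measures $\sum_{z^\delta\le p<z}h(p)\delta_{t_p}$ satisfies $m'\le m$. Along the corresponding subsequence,
$$\sum_q\theta_1(q)h(q)\to\sum_n\frac1{n!}\int\theta\,dm'^{\otimes n}.$$
Here repeated primes are negligible, and the bound $|\theta|\le C2^N$ justifies passing to the limit term by term. Since $\theta$ has constant sign on nonempty configurations, the limit is at least $I(\theta)$ in the lower case and at most $I(\theta)$ in the upper case.

For the primes below $z^\delta$, we use the fundamental lemma [FI10, Lemma 6.8]. It states the following. Suppose that $V(w)/V(y)\le K_0(\log y/\log w)^\kappa$ for $2\le w<y$, and that $r\ge9\kappa+1$. Then there are upper and lower sieves for the primes below $y$, with weights bounded by $1$ and supported on $d\le y^r$, whose main terms $\mathfrak m$ lie within $K_0^{10}e^{9\kappa-r}$ of $1$.

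Sifting finitely many primes exactly, with the Möbius function, lets us take $K_0=2$. With $y=z^\delta$ and $r=\kappa^2$, we obtain sieves $\eta^\pm$ supported on $d\le z^2$, with error $\epsilon'=2^{10}e^{9\kappa-\kappa^2}$.

In the upper case, use $\theta_1\eta^+$. In the lower case we may assume $I(\theta)>0$, and we use $\theta_1\eta^+-(\eta^+-\eta^-)$. This is a lower sieve because $\eta^+\ge\max(0,\eta^-)$. The subtracted term lowers $\mathfrak m$ by at most
$$2\epsilon'\,V(z^\delta)/V(z)\le2\epsilon'\kappa^{2\kappa}(1+o(1)).$$
So we may take $\epsilon_\kappa=2\epsilon'\kappa^{2\kappa}$. ∎

*Proof of Lemma 5.* The variable $S$ is infinitely divisible, with mean $\kappa(1-\delta)$, variance $\kappa(1-\delta^2)/2$, and jumps at most $1$. By the Berry–Esseen theorem, its distribution function is within $O(\kappa^{-1/2})=o(D)$ of the corresponding normal one. Integration by parts gives, for fixed $B\in C_c^1(\mathbb R)$,
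$$\mathbb EB\Big(\frac{S-\kappa}a\Big)=D\Big(\int B+o(1)\Big).\tag{17}$$
Also $\mathbb P(|S-\kappa|\le Ca)=O(D)$ and $\mathbb P(S\le\kappa)\to1/2$. This proves part 1.

For a general function $Y$, write $G[Y]$ for the function defined by (8). Then
$$I(G[Y_1]G[Y_2])=\mathbb E\,Y_1(S)Y_2(S).\tag{18}$$
To check this, take $Y_j(v)=e^{-i\omega_jv}$. Then $G[Y_j](A)=\mathbb EY_j(S)\prod_{t\in A}(1-Y_j(t))$, and both sides of (18) equal $\exp\int(Y_1Y_2-1)\,dm$. Fourier inversion extends (18) to functions that agree on $[0,\infty)$ with a member of $C_c^\infty$. This class contains all the functions we use, so part 2 follows from (17).

Adding a point $t$ to $A$ replaces $Y$ by $\Delta_tY$. The definition of $I$ and (18) therefore give, for $\psi(t)=t-\frac23$,
$$I(NG_b^2)=\int\mathbb E(\Delta_tY(S))^2dm(t),$$
$$I\Big(\big(U-\tfrac23N\big)^2G_b^2\Big)=\iint\psi(t)\psi(t')\,\mathbb E(\Delta_t\Delta_{t'}Y(S))^2dm(t)\,dm(t')+\int\psi(t)^2\,\mathbb E(\Delta_tY(S))^2dm(t).$$
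By Taylor's formula and (17), uniformly in $t$ and $t'$,
$$\mathbb E(\Delta_tY(S))^2=\frac{t^2D}{a^2}\Big(\int b'^2+o(1)\Big),\qquad\mathbb E(\Delta_t\Delta_{t'}Y(S))^2=\frac{t^2t'^2D}{a^4}\Big(\int b''^2+o(1)\Big).$$

Since $\int t^2dm\sim3a^3/2$, part 3 follows. Since $\int\psi(t)t^2dm=O(\kappa\delta^2)$, the mean of $(U-\frac23N)^2G_b^2$ is $o(a^2D)$. As $U-\frac23N=a(u-\tau_N^2)$, this is part 4. ∎

*Proof of Lemma 6.* For $n\ge1$, the function $\Delta_{t_1}\cdots\Delta_{t_n}Y$ is smooth and compactly supported. With $\omega=\tau/a$, Fourier inversion gives
$$G_b(A)=\frac1\pi\operatorname{Re}\int_0^\infty i^n\hat b(\tau)\,e^{-iu\tau/2}\;\mathbb Ee^{-i\omega(S-\kappa)}\prod_{j=1}^n2\sin\frac{\omega t_j}2\;d\tau.\tag{19}$$

For $\tau\le a^{1/8}$, the cumulant expansion of $S$ and the bound $n=O(a)$ give
$$\mathbb Ee^{-i\omega(S-\kappa)}\prod_j2\sin\frac{\omega t_j}2=\frac{\tau^n\prod_jt_j}{a^n}\,e^{-3a\tau^2/4+i\tau^3/6}\Big(1+O\Big(\frac{\tau+\tau^4}a\Big)\Big).$$
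The function $|\hat b(\tau)|(\tau+\tau^4)$ is bounded. So the error term contributes $O(w/a)$ to (19).

For the remaining $\tau$, we use three bounds:
$$|\mathbb Ee^{-i\omega S}|\le e^{-c\kappa\min(\omega^2,1)},\qquad J_n\ge e^{-3a},\qquad\int_1^\infty|\hat b|<\infty.$$
On $a^{1/8}\le\tau\le a$, bound each sine by its argument. This range contributes at most $Cw\,e^{3a}\sup_\tau\tau^ne^{-3ca\tau^2}=O(we^{-a})$.

On $\tau>a$, bound each sine by $1$ and use $\prod_jt_j\ge\delta^n$. This range contributes at most $Cw\,e^{3a}(2a/\delta)^ne^{-c\kappa}=O(we^{-a})$.

The event $T_n>a^{1/8}$ contributes $O(e^{-a})$ to the expectation in (10), by the same estimate as in the first range. ∎

## Appendix A. The extremal problem

*Proof of Lemma 1.* The classes $\mathcal H_x$ decrease as $x$ increases, and they are locally uniformly bounded. By Montel's theorem, the supremum is attained and $\Gamma$ is left-continuous.

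If a nonzero entire function $H$, real on $\mathbb R$, satisfies (3) up to a constant factor, then the Phragmén–Lindelöf principle gives
$$H\Big/\sup_{u\ge0}|H(u)|\in\mathcal H_x.\tag{20}$$
Let $H\in\mathcal H_x$. Since $\Psi_x(\sqrt{\tau^2-\epsilon})=\Psi_{x+\epsilon}(\tau)+O(1/|\tau|)$, the translate $H(\cdot-\epsilon)$ satisfies (3) with parameter $x+\epsilon$, up to a constant factor. Applying (20) and letting $\epsilon\downarrow0$ proves right-continuity.

By (6), the function $u\mapsto\mathrm{Ai}(x-u)$ satisfies (3) up to a constant factor. At $x=-1.01879\ldots$, its modulus is largest at $u=0$. So (20) gives $\Gamma(x)=1$ there, and $x_*\ge-1.0188$.

Conversely, suppose that $H\in\mathcal H_x$ and $H(0)=1$. Put $B(\tau)=H(\tau^2)e^{i\Psi_x(\tau)}$. In the upper half-plane, $1-\operatorname{Re}B$ is bounded, nonnegative and harmonic. Also $B(iy)=1+xy+O(y^2)$. Letting $y\downarrow0$ in Poisson's formula yields
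$$-x=\frac1\pi\int_{\mathbb R}\frac{1-\operatorname{Re}B(t)}{t^2}\,dt\ge\frac2\pi\int_0^\infty\frac{1-|\cos\Psi_x(t)|}{t^2}\,dt.$$

In particular $x<0$, so $\Psi_x$ is increasing and convex on $(0,\infty)$. Substitute $\varphi=\Psi_x(t)$. The resulting weight $1/(t^2\Psi_x'(t))$ is decreasing in $\varphi$, and $1-|\cos\varphi|$ has mean $1-2/\pi$ on every interval $[j\pi/2,(j+1)\pi/2]$. Comparing the weight on each such interval with the weight on the next, we find that the last integral is at least
$$\Big(1-\frac2\pi\Big)\int_{t_1}^\infty\frac{dt}{t^2},\qquad\text{where }\Psi_x(t_1)=\frac\pi2.$$
Since $t_1\le(3\pi/4)^{1/3}$, it follows that
$$-x\ge\frac2\pi\Big(1-\frac2\pi\Big)\Big(\frac{3\pi}4\Big)^{-1/3}>0.1738.$$

Finally, let $x>0$ and $H\in\mathcal H_x$. Averaging the subharmonic function $\log|H(\tau^2)|$ over the circle $|\tau|=r$ and using (3) gives
$$\log|H(0)|\le\frac1\pi\Big(\frac49r^3-2xr\Big).$$
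At $r^2=3x/2$, the right side is less than $-x^{3/2}/2$. ∎
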